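\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hur}{\operatorname{Hur}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

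\newenvironment{proof}{\par\noindent{\bf Proof.}}{$\qed$\par\bigskip}
\newcommand{\qed}{\enspace\vrule height6pt width4pt depth2pt}

\begin{document}

\title{Set-theoretic solutions of the Yang--Baxter equation, dihedral
quandles and a uniform stable range for Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A finite set-theoretic solution $(X,r)$ of the Yang--Baxter equation
defines an action of the braid group on $X^n$, and hence a covering
$\Hur_n$ of the space of configurations of $n$ points in the plane. The
structure algebra of $(X,r)$ is $\oplus_n H_0(\Hur_n)$. For the dihedral
quandle of an abelian group $G$ of odd order, these coverings are the
Hurwitz spaces that govern the Cohen--Lenstra moments over function
fields. Ellenberg, Venkatesh and Westerland proved that
$H_i(\Hur_n;\Q)$ stabilizes for $n\geq ai+b$, with a slope $a$ that
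depends on $G$. We show that this dependence can be removed: one may
take $a=3$ if $|G|$ is prime to $3$, and $a=5$ in general. The same
holds for every solution whose derived solution is such a quandle. As
a consequence, for an abelian $\ell$-group $G$ with $\ell\geq 5$, the
$G$-moment of the class groups of imaginary quadratic extensions of
$\F_q(t)$ has the predicted value for all odd $q>(2|G|)^6$ with
$\ell\nmid q(q-1)$.
\end{abstract}

\section{Introduction}

A braided set, or set-theoretic solution of the Yang--Baxter equation,
is a set $X$ with a bijection $r\colon X^2\to X^2$ satisfying
$r_1r_2r_1=r_2r_1r_2$ on $X^3$. Here $r_i$ applies $r$ to the
coordinates $i$ and $i+1$. The study of these objects was proposed by
Drinfeld \cite{Dr}, and its foundations were laid in
\cite{ESS,LYZ,So}. The maps $r_i$ define an action of the braid group
$B_n$ on $X^n$. The orbits of this action form a basis of the component
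$A_n$ of the structure algebra
$$A=A(\C,X,r)=\C\langle X\mid xy=zw \mbox{ if } r(x,y)=(z,w)\rangle .$$

Answering questions of Gateva-Ivanova \cite{GI}, Ced\'o, Jespers and
Okni\'nski \cite{CJO} determined the finite non-degenerate solutions
with the smallest number of orbits in $X^2$. Their idea is to pass to
the derived solution of Soloviev, which comes from a rack and has the
same orbit structure, and then to analyse the orbits of short words in
that rack. In the square-free case the minimum is attained, with two
small exceptions, exactly when the derived solution is a dihedral
quandle of odd prime order $p$. The nontrivial $r$-orbits then have
length $p$, and $\dim A_n=2p$ for all $n\geq3$, however large $p$ is.

The algebra $A$ is the bottom row of a bigraded algebra. Let $\Conf_n$
be the space of $n$-element subsets of $\C$, and let
$\Hur_n=\Hur_n(X,r)$ be its covering associated with the $B_n$-set
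$X^n$. Then $A_n=H_0(\Hur_n;\C)$. Let $G$ be a finite abelian group of
odd order and consider its dihedral quandle
\begin{equation}\label{dih}
X=G,\qquad r(x,y)=(2x-y,x).
\end{equation}
In this case $\Hur_n$ is the Hurwitz space of marked covers of a disc
with group $G\rtimes\Z/(2)$ and $n$ branch points whose local
monodromies are involutions. Its points over finite fields count
surjections from class groups of quadratic function fields onto $G$.

Ellenberg, Venkatesh and Westerland \cite{EVW} proved that
$H_i(\Hur_n;\Q)$ is periodic in $n$ for $n\geq ai+b$, where $a$ and $b$
depend on $G$. Landesman and Levy \cite{LL} computed the stable homology
and obtained the Cohen--Lenstra moment for $G$ over $\F_q(t)$, for $q$
larger than a constant depending on $G$. They later extended stability
to arbitrary finite racks, with constants depending on the rack
\cite{LL2}. The size of the threshold for $q$ is decided by the slope
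$a$, because the unstable homology is negligible in the point count
once $q>(2|G|)^{2a}$. The slope given by the proof in \cite{EVW} is at
least the degree from which $H_0$ is stable, and so it grows with the
rank of $G$. This leaves the following problem open.

\medskip
\noindent{\bf Problem.} {\em Do the Hurwitz spaces of the quandles
(\ref{dih}) have a stable range whose slope is independent of $G$?}
\medskip

In this paper we answer it in the affirmative; for $|G|$ prime, the
description of $H_0$ in \cite{CJO} also makes the constant term uniform. With a finite
braided set we associate numbers $\lambda_m\in[0,1]$ that measure how
evenly the orbits of $B_{m-1}$ in $X^m$ are spread by $r_{m-1}$. They
depend only on the derived solution. The first of them, $\lambda_3$,
compares the $r_1$-orbits with the $r_2$-orbits in $X^3$, and for the
minimal solutions of \cite{CJO} it is at most $1/\sqrt p$.

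Our results are as follows. Theorem~\ref{criterion} shows, for any
finite braided set, that if the $\lambda_m$ are small then the
stability of $A$ propagates to all the homology. The degree from which
$A$ is stable enters only the constant term of the range. In
Proposition~\ref{lambda} we bound $\lambda_m$ for all dihedral quandles
of odd order. This gives the main result, Theorem~\ref{main}:
$$H_i(\Hur_n;\Q)\cong H_i(\Hur_{n+2};\Q)\quad\mbox{ for }
n\geq a(i+1)+\nu(G),$$
where $a=3$ if $3\nmid|G|$, $a=5$ otherwise, and $\nu(G)$ is the
threshold for $i=0$. If $|G|\geq5$ is prime, the range is $n\geq3i+6$.
Finally, Theorem~\ref{CL} gives the Cohen--Lenstra moment of an abelian
$\ell$-group $G$ for $q>(2|G|)^{2a}$, a threshold polynomial in $|G|$
with an absolute exponent. We do not claim that the slopes $3$ and $5$
are optimal, and the threshold for $q$ still depends on $G$.

Several ideas are borrowed. The complex $\K$ of
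Section~\ref{prelim} is that of \cite{EVW}, and its interpretation
through modules over a differential graded algebra follows
Randal-Williams \cite{RW}. Lemma~\ref{garland} is an operator version
of Garland's vanishing argument \cite{Ga}. The closest earlier work is
that of Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}, who
obtained stable ranges for braid groups that are uniform over the
irreducible algebraic representations of symplectic groups. The
comparison argument in Theorem~\ref{criterion} is modelled on theirs.
Complexes related to $\K$ were shown to be highly connected by Sierra
and Wahl \cite{SW}. It is conceivable that \cite{MPPRW} and \cite{SW}
could be combined to give some slope independent of $G$. We know of no
such statement in the literature, and we use no result of these two
papers.

\section{Preliminaries}\label{prelim}

This section fixes the notation and records the known facts on which
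the proofs rest. Throughout, $(X,r)$ is a finite braided set and
$V=\C X$. We write $b_1,\dots,b_{n-1}$ for the standard generators of
$B_n$. They act on $V^{\otimes n}=\C[X^n]$ through
$r_1,\dots,r_{n-1}$. This action is unitary if $X^n$ is declared an
orthonormal basis. Since $\Conf_n$ is aspherical,
$$H_i(\Hur_n;\C)=H_i(B_n;V^{\otimes n}).$$
Juxtaposition makes the sum of these spaces a bigraded algebra. We call
$i$ the degree and $n$ the weight.

\begin{definition}
Write $r(x,y)=(\sigma_x(y),\gamma_y(x))$. The braided set is
non-degenerate if all $\sigma_x$ and $\gamma_y$ are bijective. In this
case its derived solution is $(X,r')$, where
$$r'(x,y)=(\gamma_x\sigma_{\gamma_y^{-1}(x)}(y),x).$$
\end{definition}

\begin{remark}\label{derived}
{\rm By \cite[Theorem~2.3]{So}, the actions of $B_n$ on $X^n$ defined
by $r$ and by $r'$ are isomorphic. Hence $\Hur_n(X,r)$ and
$\Hur_n(X,r')$ are isomorphic coverings of $\Conf_n$. For example, if
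$\varphi$ is an automorphism of $G$, then
$r(x,y)=(2x-\varphi^{-1}(y),\varphi(x))$ is a solution with derived
solution (\ref{dih}).}
\end{remark}

For $k\leq n$ let $B_k\subseteq B_n$ be generated by
$b_1,\dots,b_{k-1}$. Let $E_k$ be the orthogonal projection of
$V^{\otimes n}$ onto the $B_k$-invariant vectors. Thus $E_k$ averages
over the $B_k$-orbits, and $E_0=E_1=\id$.

\begin{definition}
For $m\geq2$, let $\lambda_m$ be the operator norm of
$E_{m-1}b_{m-1}E_{m-1}-E_m$ on $V^{\otimes m}$.
\end{definition}

The norm of this operator on $V^{\otimes n}$ is the same for all
$n\geq m$. By Remark~\ref{derived}, a non-degenerate solution and its
derived solution have the same numbers $\lambda_m$.

We next recall a small model for the homology. Put
$\mathcal C=\oplus_{k\geq0}V^{\otimes k}$, with $V^{\otimes k}$ in
degree $k$ and weight $k$. It is a coassociative coalgebra whose
coproduct has the components
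$$\Delta_{j,k-j}=\sum_w(-1)^{\ell(w)}\widetilde w\ \colon\
V^{\otimes k}\longrightarrow V^{\otimes j}\otimes V^{\otimes (k-j)}.$$
Here $w$ runs over the shortest representatives of the right cosets of
$\Sym_j\times\Sym_{k-j}$ in $\Sym_k$, $\ell(w)$ is the length of $w$,
and $\widetilde w$ is the positive braid of that length lifting $w$. In
particular,
\begin{equation}\label{delta}
\Delta_{1,k-1}=1-b_1+b_1b_2-\cdots+(-1)^{k-1}b_1\cdots b_{k-1}.
\end{equation}
Let $\Omega$ be the cobar construction of $\mathcal C$. This
differential graded algebra is freely generated by the spaces
$V^{\otimes k}$, $k\geq1$, placed in degree $k-1$ and weight $k$. Its
part of weight $n$ is the Salvetti complex of $B_n$ with coefficients in
$V^{\otimes n}$. Part (1) of the next lemma is therefore contained in
\cite{Sa,DS}; in this form it is due to Ellenberg, Tran and Westerland
\cite{ETW}. Part (2) is a general property of the cobar construction
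\cite[Section~2.2]{LV}.

\begin{lemma}\label{cobar}
\begin{enumerate}
\item[(1)] There are isomorphisms $H_i(\Omega)_n\cong H_i(\Hur_n;\C)$,
compatible with products. In particular, $H_0(\Omega)=A$.
\item[(2)] The twisted tensor product $\Omega\otimes\mathcal C$ is a
semifree resolution of the trivial left $\Omega$-module $\C$.
\end{enumerate}
\end{lemma}

Counting the compositions of $n$, we obtain
\begin{equation}\label{betti}
\sum_i\dim H_i(\Hur_n;\C)\leq(2|X|)^n .
\end{equation}

Let $\K=A\otimes_\Omega(\Omega\otimes\mathcal C)$, so that
$H(\K)=\Tor^\Omega(A,\C)$. In degree $d$ and weight $n$ this complex is
$A_k\otimes V^{\otimes d}$, where $k=n-d$. This is the space of
coinvariants of $B_k$ in $V^{\otimes n}$, and we identify it with
$\im E_k$. The generators of $\Omega$ of weight greater than $1$ map to
zero in $A$. So, by (\ref{delta}), the differential is, up to an overall
sign,
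\begin{equation}\label{diff}
\partial=\sum_{j=0}^{d-1}(-1)^jE_{k+1}\,b_{k+1}\cdots b_{k+j}\ \colon\
\im E_k\longrightarrow\im E_{k+1}.
\end{equation}
The algebra $A$ is generated by $V$, and its relations are the image of
$1-b_1$. Hence
\begin{equation}\label{low}
H_0(\K)_n=H_1(\K)_n=0\quad\mbox{ for all } n>0.
\end{equation}

\section{Finite braided sets}\label{general}

In this section we prove a stability criterion for an arbitrary finite
braided set. The first step relates the numbers $\lambda_m$ to the
homology of $\K$.

\begin{lemma}\label{garland}
Let $n>d\geq1$. If $\lambda_{n-d+1}<1/d$, then $H_d(\K)_n=0$.
\end{lemma}
\begin{proof}
Put $k=n-d$ and $\lambda=\lambda_{k+1}$. Let $f\in\im E_k$ satisfy
$\partial f=0$ and $\partial^*f=0$, where $\partial^*$ is the adjoint
of $\partial\colon\im E_{k-1}\to\im E_k$. It is enough to show that
$f=0$.

Define $g_j=b_{k+1}\cdots b_{k+j}$ for $0\leq j<d$, and
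$h_j=b_k\cdots b_{k+j-1}$ for $0\leq j\leq d$, with $g_0=h_0=1$. The
$g_j$ commute with $B_k$, and the $h_j$ commute with $B_{k-1}$. Thus
$f_j=g_jf$ belongs to $\im E_k$, and (\ref{diff}) gives
$$\partial f=\sum_{j=0}^{d-1}(-1)^jE_{k+1}f_j,\qquad
\partial^*f=\sum_{j=0}^{d}(-1)^jh_j^{-1}f.$$
The braid relations give $h_jb_t=b_{t+1}h_j$ for $k\leq t\leq k+j-2$.
Hence, for $i<j$, we have
$h_jh_i^{-1}=g_i^{-1}h_j=g_i^{-1}b_kg_{j-1}$, and so
$$\ip{h_i^{-1}f}{h_j^{-1}f}=\ip{b_kf_{j-1}}{f_i}.$$
Writing $l=j-1$, we get
\begin{equation}\label{expand}
\|\partial^*f\|^2=(d+1)\|f\|^2
-2\re\sum_{0\leq i\leq l<d}(-1)^{i+l}\ip{b_kf_l}{f_i}.
\end{equation}
Put $p_i=E_{k+1}f_i$, $q_i=f_i-p_i$ and $y_i=\|q_i\|$. Each $p_i$ is
fixed by $b_k$. Each $q_i$ lies in $\im E_k$ and is orthogonal to
$\im E_{k+1}$. Therefore
$$\ip{b_kf_l}{f_i}=\ip{p_l}{p_i}+\ip{b_kq_l}{q_i},\qquad
|\ip{b_kq_l}{q_i}|\leq\lambda y_iy_l.$$
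Moreover,
\begin{eqnarray*}
2\re\sum_{i\leq l}(-1)^{i+l}\ip{p_l}{p_i}
&=&\|\partial f\|^2+\sum_i\|p_i\|^2\;=\;d\|f\|^2-\sum_iy_i^2,\\
2\sum_{i\leq l}y_iy_l&=&\Big(\sum_iy_i\Big)^2+\sum_iy_i^2
\;\leq\;(d+1)\sum_iy_i^2.
\end{eqnarray*}
Substitution in (\ref{expand}) yields
$$0\geq\|f\|^2+\big(1-(d+1)\lambda\big)\sum_iy_i^2 .$$
Now $1-(d+1)\lambda>-1/d$ and $\sum_iy_i^2\leq d\|f\|^2$. Hence the
right hand side is positive unless $f=0$.
\end{proof}

\begin{theorem}\label{criterion}
Let $(X,r)$ be a finite braided set and let $a\geq2$ be an integer.
Suppose that
\begin{equation}\label{hyp}
\lambda_m<1/d\quad\mbox{ whenever } d\geq2\mbox{ and }
m\geq(a-1)(d-1)+1 .
\end{equation}
Let $U\in A_k$ be such that right multiplication by $U$ is a bijection
$A_n\to A_{n+k}$ for all $n\geq\nu$. Then right multiplication by $U$,
$$H_i(\Hur_n;\C)\longrightarrow H_i(\Hur_{n+k};\C),$$
is surjective for $n\geq ai+\nu$ and bijective for $n\geq a(i+1)+\nu$.
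\end{theorem}
\begin{proof}
If $d\geq2$ and $n>a(d-1)$, then $n>d$ and $n-d+1\geq(a-1)(d-1)+1$.
Thus Lemma~\ref{garland} and (\ref{low}) show that
$$H_d(\K)_n=0\quad\mbox{ whenever } n>0 \mbox{ and } n>a(d-1).$$
Let $I$ be the kernel of $\Omega\to A$. It is zero in weight $0$. For
$n>0$ the long exact sequence gives
$\Tor_d^\Omega(I,\C)_n\cong H_{d+1}(\K)_n$. Consequently,
\begin{equation}\label{cells}
\Tor_d^\Omega(I,\C)_n\neq0\quad\mbox{ implies }\quad 0<n\leq ad,
\end{equation}
and in particular $d\geq1$.

Lift $U$ to an element $\widetilde U\in\Omega$ of degree $0$ and weight
$k$. Let $P=\Omega\oplus\Omega\varepsilon$ be the mapping cone of right
multiplication by $\widetilde U$. Here $\varepsilon$ has degree $1$,
weight $k$ and differential $\widetilde U$. Then $P$ is a semifree left
$\Omega$-module, so there is an exact sequence of complexes
\begin{equation}\label{ses}
0\longrightarrow I\otimes_\Omega P\longrightarrow P\longrightarrow
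A\otimes_\Omega P\longrightarrow0 .
\end{equation}
The homology of $A\otimes_\Omega P$ consists of the kernel and the
cokernel of $U$ on $A$. It vanishes in all weights $n\geq\nu+k$.

\bigskip
{\em Claim:} $H_i(P)_n=0$ for $n\geq ai+\nu+k$.
\bigskip

We argue by induction on $i$. Suppose that $H_i(P)_n\neq0$ and
$n\geq ai+\nu+k$. By (\ref{ses}), $H_i(I\otimes_\Omega P)_n\neq0$. As
$P$ is semifree, this homology is computed by the normalized two-sided
bar complex $\mathrm{Bar}(I,\Omega,P)$. Filter this complex by the
weight of the factor in $P$. The filtration is finite in each total
weight. The only part of the differential that changes the weight of
the last factor is the action on $P$ of elements of positive weight,
and this part raises it. So the associated graded complex is
$\mathrm{Bar}(I,\Omega,\C)\otimes P$. By the K\"unneth formula there
exist $d$ and $n'$ such that
$$\Tor_d^\Omega(I,\C)_{n'}\neq0\quad\mbox{ and }\quad
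H_{i-d}(P)_{n-n'}\neq0 .$$
By (\ref{cells}), $d\geq1$ and $n'\leq ad$. This is impossible if
$i=0$. If $i>0$, the induction hypothesis gives
$n-n'<a(i-d)+\nu+k$. Hence $n<ai+\nu+k$, a contradiction. The Claim is
proved.

The result now follows from Lemma~\ref{cobar} and the exact sequence
$$H_{i+1}(P)_{n+k}\longrightarrow H_i(\Omega)_n
\stackrel{U}{\longrightarrow}H_i(\Omega)_{n+k}\longrightarrow
H_i(P)_{n+k}.$$
\end{proof}

\section{The dihedral quandles}\label{quandles}

In this section we estimate the numbers $\lambda_m$ for the braided set
(\ref{dih}). Let $G$ be a nontrivial finite abelian group of odd order.
Let $e$ be its exponent and let $p$ be the smallest prime divisor of
$e$.

For $g\geq0$ let $S_g$ be the free $\Z/(e)$-module with basis
$c_1,\dots,c_{2g}$. It carries the unimodular alternating form given by
$(c_i,c_{i+1})=1$ and $(c_i,c_j)=0$ for $|i-j|\geq2$. Let $W_g$ be the
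set of unimodular vectors of $S_g$, that is, of those $v$ for which
$(v,\cdot)$ is onto. Recall that $\Sp(S_g)$ acts transitively on $W_g$.
For a function $f$ on $W_g$ define
$$(\Theta f)(v)=\avg_{(v,w)=1}f(w),$$
where $\avg$ denotes the arithmetic mean. We have
$(\Theta^*f)(v)=(\Theta f)(-v)$. Thus both $\Theta$ and $\Theta^*$ fix
the constants.

\begin{lemma}\label{fourier}
Let $g\geq1$. On the functions with sum zero, $\Theta$ has norm at most
$p^{1/2-g}$.
\end{lemma}
\begin{proof}
By the Chinese remainder theorem, $\Theta$ is the tensor product of the
corresponding operators for the prime power factors of $e$. So we may
assume that $e=p^j$, and we use induction on $j$. If $j=1$, let $L$ be
the space of constants. If $j>1$, let $L$ be the space of functions that
factor through reduction modulo $p^{j-1}$. Both $\Theta$ and $\Theta^*$
preserve $L$, and for $j>1$ the restriction of $\Theta$ to $L$ is the
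operator for $p^{j-1}$. It remains to bound $\Theta$ on $L^\perp$.

Let $f\in L^\perp$ and extend it by zero to $S_g$. Then $f$ has sum zero
on every coset of $p^{j-1}S_g$. Let $\psi$ be a faithful character of
$\Z/(e)$, and put $\widehat f(v)=\sum_w\psi((v,w))f(w)$. Then
$\|\widehat f\|=e^g\|f\|$, and $\widehat f(tv)=0$ if $p\mid t$. For
$v\in W_g$ there are $e^{2g-1}$ vectors $w$ with $(v,w)=1$. Expanding
this condition in characters, we get
$$(\Theta f)(v)=e^{-2g}\sum_{t\in(\Z/(e))^*}\psi(-t)\widehat f(tv).$$
The units act freely on $W_g$. On each orbit, the sum above is a
convolution whose eigenvalues are the Gauss sums
$\sum_t\psi(-t)\chi(t)$. These have absolute value at most $\sqrt e$.
Therefore $\|\Theta f\|\leq e^{1/2-g}\|f\|\leq p^{1/2-g}\|f\|$.
\end{proof}

For $c\in S_g$ let $T_c$ be the transvection $v\mapsto v+(c,v)c$, and
write $T_i=T_{c_i}$. For $m\leq2g+1$ put
$Q_m=\langle T_1,\dots,T_{m-1}\rangle$. We regard $\Sp(S_{g-1})$ as the
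subgroup of $\Sp(S_g)$ acting trivially on $S_{g-1}^\perp$. The vector
$$u_g=c_1+c_3+\cdots+c_{2g-1}$$
is orthogonal to $c_1,\dots,c_{2g-1}$, and $(u_g,c_{2g})=1$. For
$s\in S_{g-1}$ and $t\in\Z/(e)$ define
$$h(s,t)\colon v\longmapsto v+(u_g,v)s+(s,v)u_g+t(u_g,v)u_g .$$
A direct calculation shows that these maps are symplectic, fix $u_g$
and satisfy
\begin{equation}\label{heis}
h(s,t)h(s',t')=h(s+s',t+t'+(s,s')),\qquad
\gamma h(s,t)\gamma^{-1}=h(\gamma s,t)
\end{equation}
for $\gamma\in\Sp(S_{g-1})$. They form a Heisenberg group $N_g$. Choose
$u^*\in S_{g-1}^\perp$ with $(u_g,u^*)=1$. Then
$h(s,t)u^*=u^*+s+tu_g$. Hence $N_g$ acts simply transitively on
$\{w\mid(u_g,w)=1\}$, and the stabilizer of $u_g$ in $\Sp(S_g)$ is
$N_g\rtimes\Sp(S_{g-1})$. Finally, $c_{2g-1}=u_g-u_{g-1}$, where
$u_0=0$. Evaluating both sides on a vector, we get
\begin{equation}\label{trans}
T_{2g-1}=h(-u_{g-1},1)\,T_{u_{g-1}} .
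\end{equation}

The next lemma goes back to A'Campo \cite{AC}. We include a short
proof.

\begin{lemma}\label{generation}
For $g\geq1$, $Q_{2g}=N_g\rtimes\Sp(S_{g-1})$ and $Q_{2g+1}=\Sp(S_g)$.
\end{lemma}
\begin{proof}
We use induction on $g$. The group $Q_{2g}$ fixes $u_g$. If $g=1$, then
$T_1=h(0,1)$ generates $N_1$. Let $g>1$. Then $Q_{2g}$ contains
$Q_{2g-1}=\Sp(S_{g-1})$. By (\ref{heis}) and (\ref{trans}), it contains
$h(s,1)$ for all $s\in W_{g-1}$. These elements generate $N_g$ modulo
its centre $\{h(0,t)\}$. Their commutators $h(0,2(s,s'))$ generate the
centre, because $e$ is odd. This proves the first equality.

Let $O$ be the orbit of $u_g$ under $Q_{2g+1}$. It contains
$T_{2g}^{-1}u_g=u_g+c_{2g}$. Applying $N_g$, we see that it contains
every $w$ with $(u_g,w)=1$. It follows that $v\in O$ and $(v,w)=1$ imply
$w\in O$. So the characteristic function $1_O$ satisfies
$\Theta1_O\geq1_O$. Equality holds, since $\Theta$ preserves sums. By
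Lemma~\ref{fourier}, $1_O$ is constant. Thus $Q_{2g+1}$ is transitive
on $W_g$ and contains the stabilizer of $u_g$. Hence it equals
$\Sp(S_g)$.
\end{proof}

\begin{proposition}\label{lambda}
For the dihedral quandle of $G$ and every $g\geq1$,
$$\lambda_{2g+1}\leq p^{1/2-g}\quad\mbox{ and }\quad
\lambda_{2g+2}\leq\frac1{p^g-1}.$$
\end{proposition}
\begin{proof}
With $(x_1,\dots,x_{2g+1})\in G^{2g+1}$ associate the element
$z=x_1-x_2+\cdots+x_{2g+1}$ and the homomorphism
$\phi\colon S_g\to G$ defined by $\phi(c_i)=x_i-x_{i+1}$. This is a
bijection from $G^{2g+1}$ onto $G\times\Hom(S_g,G)$. The map $r_i$
fixes $z$ and replaces $\phi$ by $\phi T_i$. Hence $V^{\otimes(2g+1)}$
is a unitary representation of $\Sp(S_g)$, through
$\gamma\phi=\phi\gamma^{-1}$. In it, $b_i$ acts as $T_i^{-1}$ and $E_m$
is the average over $Q_m$.

First we consider $\lambda_{2g+1}$. It is at most the norm of
$E_{2g}T_{2g}^{-1}E_{2g}-E_{2g+1}$ in the right regular representation
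of $\Sp(S_g)$. By Lemma~\ref{generation}, the image of $E_{2g}$ there is
the space of functions on $\Sp(S_g)/Q_{2g}=W_g$. The $Q_{2g}$-orbit of
$T_{2g}^{-1}u_g$ is $\{w\mid(u_g,w)=1\}$. So $E_{2g}T_{2g}^{-1}$ acts on
this space as $\Theta$, while $E_{2g+1}$ projects onto the constants.
The first inequality follows from Lemma~\ref{fourier}.

Next we consider $\lambda_{2g+2}$. We work in $V^{\otimes(2g+3)}$, on
which $Q_{2g+2}=N_{g+1}\rtimes\Sp(S_g)$ acts. Passing to adjoints, we
have to bound $\|E_{2g+1}T_{2g+1}\xi\|$ for a unit vector $\xi$ that is
fixed by $\Sp(S_g)$ and satisfies $E_{2g+2}\xi=0$. By (\ref{heis}) and
(\ref{trans}),
$$E_{2g+1}T_{2g+1}\xi=D\xi,\quad\mbox{ where }
D=\avg_{s\in W_g}h(s,1).$$
The projection of $\xi$ onto the $N_{g+1}$-invariant vectors is fixed
by $Q_{2g+2}$, and so it is zero. It is therefore enough to bound $D$
in a nontrivial irreducible representation of $N_{g+1}$. Such a
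representation, and also $D$, is a tensor product over the prime power
factors of $e$. Every factor of $D$ has norm at most $1$, so we may
assume that $e$ is a power of $p$.

Let $\chi$ be the central character, viewed as a character of
$\Z/(e)$. Let $D_0$ and $D_1$ be the averages of $h(s,0)$ over $S_g$
and over $pS_g$, respectively. As $W_g=S_g\setminus pS_g$, we have
$$D=\chi(1)\,\frac{D_0-p^{-2g}D_1}{1-p^{-2g}},\qquad\|D_1\|\leq1 .$$
If $\chi$ is trivial, then the representation is a nontrivial character
of $S_g$, and $D_0=0$. Otherwise, (\ref{heis}) gives
$$D_0^*D_0=\avg_{w\in S_g}\Big(h(w,0)\avg_{s\in S_g}\chi(-(s,w))\Big).$$
The inner average vanishes for $w\in W_g$, so
$\|D_0\|^2\leq p^{-2g}$. In both cases
$$\|D\|\leq\frac{p^{-g}+p^{-2g}}{1-p^{-2g}}=\frac1{p^g-1},$$
and the result follows.
\end{proof}

\section{Braided sets with a dihedral derived solution}\label{sect-main}

We keep the notation of Section~\ref{quandles}. To apply
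Theorem~\ref{criterion} we also need stability for the structure algebra
$A$ of (\ref{dih}). Let $U\in A_2$ be the sum of the words $xx$, for
$x\in X$. The following lemma is a version of \cite[Lemma~3.5]{EVW}, and
its last assertion comes from \cite{CJO}.

\begin{lemma}\label{zero}
There is a least integer $\nu(G)\geq2$ such that multiplication by $U$
is a bijection $A_n\to A_{n+2}$ for all $n\geq\nu(G)$. If $|G|$ is
prime, then $\nu(G)\leq3$.
\end{lemma}
\begin{proof}
We compute in the structure monoid, whose relations are
$xy=(2x-y)x$. Every word $xx$ is central. Define the span of a nonempty
word as the smallest coset of a subgroup of $G$ that contains its
letters. The relations preserve the span. Let $M_n^Y$ be the set of
elements of length $n$ and span $Y$.

Let $w\in M_n^Y$, let $z$ be a letter of $w$, and put $x'=2z-x$. Then
$zxx=x'x'z$, and so $wxx=wx'x'$. Since $|G|$ is odd, the reflections in
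the letters of $w$ generate a group that is transitive on $Y$. Hence
$w\mapsto wxx$ defines a map $\mu\colon M_n^Y\to M_{n+2}^Y$ that is
independent of $x\in Y$.

If $n\geq2|G|$, then some letter $x$ occurs at least three times in a
given word of length $n+2$. The relations allow us to move two copies of
$x$ to the right end. The remaining word still contains $x$, so it has
the same span. Thus $\mu$ is surjective. The sets $M_n^Y$ are finite,
and therefore $\mu$ is bijective for all large $n$. For $w\in M_n^Y$,
the element $wU$ is the sum of $|Y|\mu(w)$ and of words of strictly
larger span. Hence $U$ is block triangular, and it is bijective whenever
all the maps $\mu$ are.

Suppose that $|G|=p$ and $n\geq3$. By \cite[Proposition~4.2]{CJO} and
its proof, the elements of length $n$ are the $p$ constant words and
$p$ further elements, which have distinct images in the dihedral group
of order $2p$. The map $\mu$ does not change this image. So it is
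bijective.
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}\label{main}
Let $G$ be a nontrivial finite abelian group of odd order. Put $a=3$ if
$3\nmid|G|$, and $a=5$ otherwise. Let $(X,r)$ be a finite non-degenerate
braided set whose derived solution is isomorphic to the dihedral quandle
of $G$. Then
$$H_i(\Hur_n(X,r);\Q)\cong H_i(\Hur_{n+2}(X,r);\Q)\quad\mbox{ for all }
n\geq a(i+1)+\nu(G).$$
For the dihedral quandle itself, the isomorphism is multiplication by
$U$.
\end{theorem}
\begin{proof}
By Remark~\ref{derived}, we may assume that $(X,r)$ is given by
(\ref{dih}). Since $U$ has rational coefficients, we may replace $\Q$ by
$\C$. In view of Theorem~\ref{criterion} and Lemma~\ref{zero}, it
remains to verify (\ref{hyp}). By Proposition~\ref{lambda},
$$\lambda_3\leq p^{-1/2}\quad\mbox{ and }\quad
\lambda_m\leq\frac1{p^{(m-2)/2}-1}\quad\mbox{ for } m\geq4 .$$

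Suppose that $p\geq5$ and $a=3$. The pairs to be considered satisfy
$2\leq d\leq(m+1)/2$. If $m=3$, then $d=2$ and
$\lambda_3\leq1/\sqrt5<1/2$. If $m\geq4$, then
$5^{(m-2)/2}-1>(m+1)/2\geq d$.

Suppose that $p=3$ and $a=5$. Then $2\leq d\leq(m+3)/4$, so $m\geq5$,
and $3^{(m-2)/2}-1>(m+3)/4\geq d$.

In both cases (\ref{hyp}) holds, and the proof is complete.
\end{proof}

The stable groups are known. For $n\geq2$ the dimension $\beta_i$ of
$H_i(\Conf_n;\Q)$ is $1$ for $i=0,1$, and it is $0$ for $i\geq2$
\cite{Ar}. Landesman and Levy \cite{LL} proved the following for the
quandle (\ref{dih}): if $i$ is fixed and $n$ is large, then
$\dim H_i(Z;\Q)=\beta_i$ for every component $Z$ of $\Hur_n$ that
corresponds to a word of span $G$. Combining this with
Theorem~\ref{main} gives their conclusion in the uniform range.

\begin{corollary}\label{components}
In the situation of Theorem~\ref{main}, let $n\geq a(i+1)+\nu(G)$. Then
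$H_i(Z;\Q)\to H_i(\Conf_n;\Q)$ is an isomorphism for every component $Z$
of $\Hur_n(X,r)$.
\end{corollary}
\begin{proof}
We may assume that $(X,r)$ is given by (\ref{dih}). A component whose
span is a coset of a subgroup $G'$ is isomorphic to a component of full
span for $G'$, or to $\Conf_n$ if $G'=0$. So, by \cite{LL},
$$\dim H_i(\Hur_{n+2t};\Q)=\beta_i\dim A_{n+2t}$$
for large $t$. By Theorem~\ref{main} and Lemma~\ref{zero}, both sides
are independent of $t\geq0$. Hence the equality holds for $t=0$. Each of
the $\dim A_n$ components of $\Hur_n$ is a finite covering of $\Conf_n$,
so its rational homology maps onto that of $\Conf_n$. The result follows
by comparing dimensions.
\end{proof}

For the minimal solutions of \cite{CJO}, the constant term is also
independent of the solution.

\begin{corollary}
Let $(X,r)$ be a finite square-free non-degenerate braided set with
$|X|\geq5$ and $\dim A_2=2|X|-1$. If $n\geq3i+6$, then
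$\dim H_i(\Hur_n;\Q)$ equals $2|X|$ for $i=0,1$, and it equals $0$ for
$i\geq2$.
\end{corollary}
\begin{proof}
By \cite[Corollary~5.6 and Proposition~4.2]{CJO}, the derived solution
is the dihedral quandle of prime order $|X|$, and $\dim A_n=2|X|$ for
$n\geq3$. Now apply Lemma~\ref{zero} and Corollary~\ref{components}.
\end{proof}

\section{Class groups of quadratic function fields}

We conclude with the arithmetic consequence. Let $\ell$ be an odd prime,
let $G$ be a nontrivial finite abelian $\ell$-group, and let $q$ be an
odd prime power with $\ell\nmid q(q-1)$. For odd $n$, consider the
fields $\F_q(t)(\sqrt f)$, where $f\in\F_q[t]$ is square-free of degree
$n$. Let $m_n(G)$ be the average, over these fields, of the number of
surjections from the class group onto $G$. The Cohen--Lenstra heuristics
predict that $m_n(G)$ tends to $1$.

Sections 7 and 8 of \cite{EVW} provide a scheme $\mathcal X_n$ over
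$\F_q$, finite \'etale over the configuration scheme $\Conf_n$, with the
following properties.
\begin{enumerate}
\item[(i)] $m_n(G)=|\mathcal X_n(\F_q)|/(q^n-q^{n-1})$.
\item[(ii)] For a suitable prime $\ell'$, the geometric $\ell'$-adic
Betti numbers of $\mathcal X_n$ are the Betti numbers of the quotient,
by the conjugation action of $G\rtimes\Z/(2)$, of the union of the
components of $\Hur_n$ of span $G$.
\item[(iii)] For large $n$, exactly one geometric component of
$\mathcal X_n$ is defined over $\F_q$.
\end{enumerate}
The point count below is that of \cite{EVW,LL}. The new ingredient is
the value of the exponent.

\begin{theorem}\label{CL}
Suppose that $\ell\geq5$ and $q>(2|G|)^6$, or that $\ell=3$ and
$q>(2|G|)^{10}$. Then $m_n(G)\to1$ as $n\to\infty$ through the odd
integers. More precisely, with $a$ as in Theorem~\ref{main},
$$m_n(G)=1+O_{G,q}\Big(\big(2|G|\,q^{-1/(2a)}\big)^n\Big).$$
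\end{theorem}
\begin{proof}
Let $n$ be large and put $i_0=(n-\nu(G))/a-1$. We use geometric
$\ell'$-adic cohomology, and $F$ denotes the geometric Frobenius. The
scheme $\mathcal X_n$ is smooth of dimension $n$. So the trace formula
and Poincar\'e duality give
\begin{equation}\label{trace}
q^{-n}|\mathcal X_n(\F_q)|=
\sum_i(-1)^i\operatorname{tr}\big(F^{-1}\mid H^i(\mathcal X_n)\big).
\end{equation}

Each component of the quotient in (ii) is an intermediate covering
between a component of $\Hur_n$ and $\Conf_n$. By
Corollary~\ref{components}, its $i$-th Betti number is $\beta_i$ for
$i\leq i_0$. The natural map
$$H^0(\mathcal X_n)\otimes H^i(\Conf_n)\longrightarrow H^i(\mathcal X_n)$$
is injective and commutes with $F$. It is therefore bijective for
$i\leq i_0$. The Frobenius acts on $H^1(\Conf_n)$ as multiplication by
$q$, and its inverse has trace $1$ on $H^0(\mathcal X_n)$, by (iii).
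Hence the terms of (\ref{trace}) with $i\leq i_0$ add up to $1-q^{-1}$.

By Deligne's theorem, the eigenvalues of $F^{-1}$ on
$H^i(\mathcal X_n)$ have absolute value at most $q^{-i/2}$. By (ii) and
(\ref{betti}), the remaining terms of (\ref{trace}) contribute at most
$(2|G|)^nq^{-i_0/2}$ in absolute value. The estimate now follows from
(i). The hypothesis on $q$ says that $2|G|\,q^{-1/(2a)}<1$, so the error
term tends to zero.
\end{proof}

\end{document}
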